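\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\M{\mathfrak M}
\def\N{\mathfrak N}
\def\W{\mathfrak W}
\def\cD{{\cal D}}
\def\cL{{\cal L}}
\def\spc{{\rm sp}}
\def\e{\varepsilon}
\def\pf{\noindent{\bf Proof.}\quad}
\def\qed{\hfill$\Box$\medskip}
\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{ex}[defin]{Example}

\begin{document}
\title{Single generators for invariant subspaces on ordered groups and flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a compact abelian group with ordered dual $\Gamma$. We show that every invariant subspace of $L^p(G)$, $1\le p\le\infty$, is generated by one bounded function, provided that $\Gamma$ has no strictly monotone chain of principal convex subgroups indexed by $\omega_1$. The proviso is necessary, and it holds for all archimedean orders and all countable groups. This answers the single generator problem of Helson and Lowdenslager in the affirmative, and contradicts a published negative answer. We also obtain single generators for the subspaces defined by cocycles over an arbitrary aperiodic flow.

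A.M.S. Subject Classification: 43A17, 47A15, 46J15.

Keywords: orders, invariant subspace, single generator, cocycle, flow, Beurling's Theorem
\end{abstract}

\section{Introduction}

Helson and Lowdenslager \cite{hl1,hl2} moved the theory of Hardy spaces from the circle to compact abelian groups with ordered dual. The F.\ and M.\ Riesz Theorem survives this move. Asmar and Montgomery-Smith \cite{ams} extended it to actions on measure spaces by cutting the dual group along its convex subgroups and treating each layer as a flow, in the manner of Forelli \cite{forelli}.

Beurling's Theorem \cite{beurling} is more delicate. On the circle every invariant subspace is generated by one function. When the dual group is a dense subgroup of $\R$, the simply invariant subspaces are described by cocycles \cite{hl2}, and in general they are not of the form $qH^2$. The {\em single generator problem}, which goes back to Helson and Lowdenslager, asks whether one generator is nevertheless enough. Its basic case is the space $H^2_0$ of analytic functions of mean zero. An account is in \cite{helson}, where it is shown that two generators suffice for archimedean orders.

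Tanaka \cite{t1} constructed a class of ergodic flows for which $H^2_0$ has a single generator. Later he published a negative answer to the original problem \cite{t2}: the main theorem there states that $H^2_0$ has no single generator when the dual group is dense in $\R$.

In this paper we prove that the answer is affirmative, and we determine all orders for which it is so (see Theorem~\ref{main} below). {\em Every invariant subspace has a single generator if and only if the principal convex subgroups contain no strictly monotone chain indexed by $\omega_1$.} The generator can always be taken bounded. This is incompatible with the main theorem of \cite{t2}. We do not attempt to locate the faulty step in that paper. Instead we treat the disputed case separately in Theorem~\ref{h20}, with a short proof based on the theorems of Runge and Fej\'er.

The generator is an infinite product of invertible analytic functions whose means tend to zero geometrically. Its factors oscillate on slower and slower scales. Each factor is made very small on a set of small measure, and this leaves room to cancel the argument of the next factor without increasing the supremum norm. The amount of room required does not depend on the next factor, because an argument only has to be cancelled modulo $2\pi$.

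Several ingredients are borrowed. Multiplying a slow function by a fast polynomial that is close to $1$ on most of the circle is a device from Menshov-type constructions; see \cite{ko}. The passage from a subspace to a cocycle is from \cite{hl2}, and the approximation of cocycles by coboundaries on towers is classical. The use of one flow for each layer of the order follows \cite{ams}. The enlargement of $H^\infty$ in Section~5 is in the spirit of Nakazi's work on weak-* Dirichlet algebras \cite{nakazi}.

In the rest of this section we fix notation. Section~2 collects facts about orders. Section~3 contains the product construction and the case of $H^2_0$. Section~4 treats flows. In Section~5 we decompose an arbitrary invariant subspace along the convex subgroups, and Section~6 contains the main theorem and some consequences.

Throughout, $G$ is a compact abelian group with Haar probability measure $m$ on its Baire sets. The dual group $\Gamma\ne\{0\}$ is written additively and is totally ordered, with $P=\{\gamma:\gamma\ge0\}$. The character corresponding to $\gamma$ is $\chi_\gamma$. The spectrum of a function is the support of its Fourier transform. For $S\subset\Gamma$, let $L^p_S$ consist of the functions in $L^p(G)$ with spectrum in $S$. Put $H^p=L^p_P$ and $H^p_0=L^p_{P\setminus\{0\}}$.

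\begin{defin}
A closed subspace $\M$ of $L^p(G)$ (weak-* closed if $p=\infty$) is invariant if $\chi_\gamma\M\subset\M$ for all $\gamma\ge0$. It is generated by a set of functions if it is the smallest invariant subspace containing them.
\end{defin}

We write $[X]$ for the closed linear span of $X$ in $L^2$. The bounded functions that multiply a closed subspace of $L^2$ into itself form a weak-* closed algebra. Thus $f$ generates $\M\subset L^2(G)$ exactly when $\M=[fH^\infty]$. If $B$ is any algebra of bounded functions and $\M=[fB]$, we say that $f$ generates $\M$ over $B$. We often use the fact that a uniformly bounded sequence which converges in $L^1$ also converges in $L^2$, even after multiplication by a fixed $L^2$ function.

The following standard result \cite[Chapter V, Section 6]{gamelin} allows us to work in $L^2$.

\begin{prop}\label{lp}
For $1\le p<\infty$, the map $\M\mapsto\M\cap L^\infty$ is a bijection from the invariant subspaces of $L^p(G)$ onto those of $L^\infty(G)$. Its inverse is closure in $L^p$.
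\end{prop}

We also need a familiar lemma on modules.

\begin{lemma}\label{module}
Let $\cal A$ be a unital weak-* closed self-adjoint subalgebra of $L^\infty$. Let $\W$ be a closed $\cal A$-submodule of $L^2$ such that $\xi\overline{\xi'}$ is $\cal A$-measurable for all $\xi,\xi'\in\W$. Then $\W=q[{\cal A}]$, where $|q|$ is an indicator function belonging to $\cal A$.
\end{lemma}

\pf For $\xi\in\W$, the function $|\xi|$ is $\cal A$-measurable, so ${\rm sgn}\,\xi=\lim_{\eta\downarrow0}\xi/(|\xi|+\eta)$ lies in $\W$. Let $q$ be the sum of a maximal family of nonzero functions of this form with disjoint supports. Every $\xi\in\W$ vanishes off the support of $q$, and so $\xi=q(\xi\overline q)$. \qed

\section{Orders on discrete abelian groups}

A {\em principal convex subgroup} is a set of the form
$$C=\{\gamma:\ |\gamma|\le n\lambda \mbox{ for some } n\ge1\},\qquad \lambda>0.$$
These subgroups form a chain $\Pi$ under inclusion. For $C\in\Pi$, let $D_C$ be the union of $\{0\}$ and the smaller members of $\Pi$. The sets $C\setminus D_C$ partition $\Gamma\setminus\{0\}$. By H\"older's Theorem (see \cite{fuchs} or \cite[Section 2]{ams}), there is a homomorphism $\psi_C:C\to\R$ with kernel $D_C$ that is positive on the positive elements of $C\setminus D_C$.

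Fix a positive $\lambda_C\in C\setminus D_C$. If $\psi_C(C)$ is cyclic, choose $\lambda_C$ so that $\psi_C(\lambda_C)$ generates it. For a convex subgroup $C$, we write $\mu>C$ if $\mu$ is positive and not in $C$. A function is {\em $C$-measurable} if it is a function on $G/C^\perp$. For an integrable function this says that the spectrum lies in $C$.

For $C\in\Pi$, let $T^C$ be the translation flow on $G/C^\perp$ determined by
$$\chi_\gamma\circ T^C_t=e^{it\psi_C(\gamma)}\chi_\gamma\qquad(\gamma\in C).$$
Its invariant functions are the $D_C$-measurable ones.

\begin{defin}
The order satisfies condition {\rm (C)} if $\Pi$ contains no strictly increasing and no strictly decreasing family indexed by $\omega_1$.
\end{defin}

Condition (C) holds if $\Gamma$ is countable. It also holds if the order is archimedean, since then $\Pi=\{\Gamma\}$. By transfinite recursion, (C) implies that every nonempty subset of $\Pi$ has a countable subset that is both cofinal and coinitial in it.

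\begin{lemma}\label{countable}
Assume {\rm (C)}, and let $\varphi:\Pi\to[0,1]$ be nondecreasing. There is a countable $\Pi'\subset\Pi$ such that, for every $C\in\Pi$,
$$\varphi(C)=\sup\{\varphi(C'):C'\in\Pi',\ C'\subseteq C\}=\inf\{\varphi(C'):C'\in\Pi',\ C'\supseteq C\},$$
both sets being nonempty.
\end{lemma}

\pf Only countably many points of $R=\varphi(\Pi)$ fail to be limits of $R$ from both sides. Let $R'$ be a countable dense subset of $R$ containing them. For each $r\in R'$ choose a countable cofinal and coinitial subset of $\varphi^{-1}(r)$, and let $\Pi'$ be the union of these sets. If $\varphi(C)\in R'$, the assertion is clear. Otherwise $\varphi(C)$ is a limit of $R'$ from both sides. \qed

\section{Cancellation of arguments}

Integrals over the unit circle $\T$ are taken with respect to normalized arc length.

\begin{lemma}\label{runge}
For every $\e>0$ there are polynomials $u,v$, with $u(0)\ge1$ and $v(0)=0$, such that the functions
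$$\Phi(z,\theta)=\exp\big(-2\pi u(z)+i\theta v(z)\big),\qquad \sigma(z)=\exp\big(-2\pi i\,{\rm Im}\,u(z)\big),$$
$$\rho(z)=\max_{-2\pi\le\theta\le2\pi}\big|\Phi(z,\theta)-\sigma(z)e^{i\theta}\big|$$
have the following properties:\\
(i) $|\Phi(z,\theta)|\le1$ for $|z|\le1$ and $-2\pi\le\theta\le2\pi$;\\
(ii) $\int_\T\rho<\e$.
\end{lemma}

\pf Let $J\subset\T$ be an open arc of measure $\eta$. By Runge's Theorem, $1/z$ is a uniform limit of polynomials on $\T\setminus J$. Hence there is a polynomial $v$ with
\begin{equation}\label{v}
v(0)=0,\qquad |v-1|<\eta\ \mbox{ on }\T\setminus J.
\end{equation}
Choose a polynomial $u$, with $u(0)$ real, such that $|v-1|\le{\rm Re}\,u\le|v-1|+\eta$ on $\T$. Since $|v-1|$ is subharmonic, ${\rm Re}\,u\ge|v-1|$ on the closed disc. In particular $u(0)\ge1$.

Now $\Phi=\sigma e^{i\theta}e^w$, where $w=-2\pi\,{\rm Re}\,u+i\theta(v-1)$. On the closed disc ${\rm Re}\,w\le0$, which gives (i). On $\T\setminus J$ we have $|w|\le6\pi\eta$, so $\rho\le6\pi\eta$ there. On $J$ we have $\rho\le2$. Thus (ii) holds for small $\eta$. \qed

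For the rest of the paper put $\e_n=2^{-n}$, and let $u_n,v_n,\Phi_n,\sigma_n,\rho_n$ be the functions that Lemma~\ref{runge} provides for $\e_n$. Both $\sigma_n$ and $\rho_n$ are Lipschitz on the closed disc, and $|\sigma_n|=1$.

\begin{prop}\label{product}
Let $(\Omega,m)$ be a probability space and $B$ a norm closed unital subalgebra of $L^\infty(m)$. For $n\ge1$, let $z_n\in B$ satisfy $|z_n|\le1$. Let $\theta_n$ be real, with $|\theta_n|\le2\pi$ and $z_n\theta_n\in B$. Let $q_n$ be unimodular, and put $h_n=q_n\sigma_n(z_n)$. Suppose that
\begin{equation}\label{hyp}
\int\rho_n(z_n)\,dm\le\e_n,\qquad \|e^{i\theta_n}-q_n\overline{h_{n+1}}\|_1\le\e_n .
\end{equation}
Then there are functions $f,f_n,g_n$ of modulus at most $1$ and constants $c_n\to0$ such that:\\
(i) $f=g_nf_n$, and $g_n$ is an invertible element of $B$;\\
(ii) $\|f_n-h_n\|_1\le4\e_n$;\\
(iii) $g_n-c_n\in\sum_{k<n}(z_kB+z_k\theta_kB)$.
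\end{prop}

\pf Put $a_n=\Phi_n(z_n,\theta_n)$, so that $|a_n|\le1$. Since $v_n(0)=0$, the exponent defining $a_n$ differs from $-2\pi u_n(0)$ by an element of the ideal $z_nB+z_n\theta_nB$. Hence $a_n$ is invertible in $B$, and $a_n-e^{-2\pi u_n(0)}$ lies in this ideal. Also
$$|a_nh_{n+1}-h_n|\le\big|a_n-\sigma_n(z_n)e^{i\theta_n}\big|+\big|e^{i\theta_n}h_{n+1}-q_n\big|,$$
so $\|a_nh_{n+1}-h_n\|_1\le2\e_n$ by (\ref{hyp}). Therefore
$$f_n=\lim_{N\to\infty}a_na_{n+1}\cdots a_{N-1}h_N$$
exists in $L^1$ and satisfies (ii). Moreover $f_n=a_nf_{n+1}$. Take $f=f_1$, $g_n=a_1\cdots a_{n-1}$, and $c_n=\prod_{k<n}e^{-2\pi u_k(0)}\le e^{-2\pi(n-1)}$. \qed

The basic case of the single generator problem follows at once.

\begin{thm}\label{h20}
If $\Gamma$ is a dense subgroup of $\R$, then $H^2_0$ is generated by a bounded function.
\end{thm}

\pf By taking Fej\'er means, choose trigonometric polynomials $t_n$ and $y_n$ on $\T$, with $t_n$ real, $|t_n|\le\pi$ and $|y_n|\le1$, such that
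$$\int_\T|e^{it_n}-\overline{\sigma_n}|\le\e_n,\qquad \int_\T|y_n-\sigma_n|\le\e_n .$$
Let $d_n\ge1$ bound their degrees. Choose positive $\lambda_n\in\Gamma$ with $d_{n+1}\lambda_{n+1}\le\lambda_n/2$. Then $d_n\lambda_n\to0$. Put
$$z_n=\chi_{\lambda_n},\qquad \theta_n=t_{n+1}(z_{n+1}),\qquad q_n=1.$$
Both $z_n$ and $z_n\theta_n$ lie in $H_0^\infty$. Each $z_n$ is uniformly distributed on $\T$, so (\ref{hyp}) holds. Apply Proposition~\ref{product} with $B=H^\infty$. We have $\|f_n-y_n(z_n)\|_1\le5\e_n$.

It follows that $f=\lim g_ny_n(z_n)$ in $L^1$. The $n$th function has spectrum in $[-d_n\lambda_n,\infty)$, so $f\in H^\infty$. Then $f_n=g_n^{-1}f\in H^\infty$. Since $g_n-c_n\in H_0^\infty$, we get $\int f=c_n\int f_n\to0$. Thus $f\in H^\infty_0$.

Let $\lambda>0$ be in $\Gamma$. For large $n$ the function $\chi_\lambda\overline{y_n(z_n)}\,g_n^{-1}$ belongs to $H^\infty$. Its product with $f$ is $\chi_\lambda\overline{y_n(z_n)}f_n$, which tends to $\chi_\lambda$ in $L^2$. Hence $[fH^\infty]=H^2_0$. \qed

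\section{Flows and cocycles}

In this section $(T_t)_{t\in\R}$ is a jointly measurable, measure preserving flow on a probability space $(\Omega,m)$. We write $T_tf=f\circ T_t$, and we assume that this group is strongly continuous on $L^2$.

\begin{defin}
The flow is aperiodic if for every $\eta>0$ there is a real measurable function $\tau$ such that
\begin{equation}\label{aper}
m\{x:\ \tau(T_tx)\ne\tau(x)+t\}\le\eta|t|\qquad(t\in\R).
\end{equation}
\end{defin}

\begin{ex}\label{examples}
{\rm (a) If $\psi_C(C)$ is dense in $\R$, then $T^C$ is aperiodic. Take $\lambda\in C$ with $\psi_C(\lambda)$ small and positive, and let $\tau=(\arg\chi_\lambda)/\psi_C(\lambda)$, with the argument in $[0,2\pi)$.

\noindent (b) A flow on a Lebesgue space whose periodic points form a null set can be represented as a flow under a function with any prescribed lower bound \cite{ak,krengel}. The height function then satisfies (\ref{aper}).}
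\end{ex}

A {\em cocycle group} over $T$ is a strongly continuous unitary group $(V_t)$ on $L^2(m)$ such that
$$V_t(a\xi)=(T_ta)(V_t\xi)\qquad(a\in L^\infty,\ \xi\in L^2).$$
Then $V_t\xi=A_tT_t\xi$, where $A_t=V_t1$ is unimodular and $A_{t+s}=A_tT_t(A_s)$. The group $T$ itself is an example.

Let $\spc_V\xi\subset\R$ be the support of the spectral measure of $\xi$, with the convention that a vector with $V_t\xi=e^{irt}\xi$ has spectrum $\{r\}$. We have $T_t(\xi\overline y)=V_t\xi\,\overline{V_ty}$. The usual rule for the spectrum of a product (see \cite{arveson}) gives, for bounded $a$ and $y$,
\begin{equation}\label{spectra}
\spc_V(a\xi)\subset\overline{\spc_Ta+\spc_V\xi},\qquad
\spc_T(\xi\overline y)\subset\overline{\spc_V\xi-\spc_Vy}.
\end{equation}
Let $H^\infty(T)$ be the algebra of bounded $a$ with $\spc_Ta\subset[0,\infty)$. It is dense in the spectral subspace of $T$ for $[0,\infty)$. Indeed, it contains the bounded invariant functions, and also the averages of bounded functions against integrable kernels with positive frequencies.

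Let $\M_V$ be the spectral subspace of $V$ for the open half-line $(0,\infty)$. By (\ref{spectra}) it is an $H^\infty(T)$-module.

\begin{thm}\label{flow}
Let $V$ be a cocycle group over an aperiodic flow $T$. Then $\M_V$ is generated over $H^\infty(T)$ by a function of modulus at most $1$.
\end{thm}

For $V=T$, this gives a single generator for the space $H^2_0$ of every aperiodic flow.

We measure how slowly a function varies by
$$\ell_V(\xi)=\sup_{t\ne0}\|V_t\xi-\xi\|_1/|t| .$$
For unimodular $q,q',h$ we have
\begin{equation}\label{ell}
\ell_V(qh)\le\ell_V(q)+\ell_T(h),\qquad \ell_T(q\overline{q'})\le\ell_V(q)+\ell_V(q').
\end{equation}
Fix $k\ge0$ on $\R$ such that $\int k=1$, $\kappa=\int|t|k(t)\,dt<\infty$, and $\widehat k$ vanishes off $[-1,1]$. Put $K^V_\delta\xi=\int\delta k(\delta t)V_t\xi\,dt$. Then
\begin{equation}\label{smooth}
\spc_V(K^V_\delta\xi)\subset[-\delta,\delta],\quad
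\|K^V_\delta\xi\|_\infty\le\|\xi\|_\infty,\quad
\|K^V_\delta\xi-\xi\|_1\le\kappa\,\ell_V(\xi)/\delta .
\end{equation}

\begin{lemma}\label{slow}
Let $T$ be aperiodic.\\
(i) For every cocycle group $V$ there are unimodular functions $q$ with $\ell_V(q)$ arbitrarily small.\\
(ii) If $h$ is unimodular and $\delta>0$, there is a real $\theta$ with $|\theta|\le2\pi$, $\spc_T\theta\subset[-\delta,\delta]$, and $\|e^{i\theta}-h\|_1\le\pi\kappa\,\ell_T(h)/\delta$.\\
(iii) For every $n$ and every $\lambda>0$, there is a function $z$ with $|z|\le1$, $\spc_Tz\subset[\lambda/2,3\lambda/2]$, and $\int\rho_n(z)\,dm\le\e_n$.
\end{lemma}

\pf (i) Since $t\mapsto A_t$ is continuous into $L^2$, it has a jointly measurable unimodular version $A(t,x)$. For almost every $(t,s,x)$,
$$A(t+s,x)=A(t,x)A(s,T_tx).$$
For fixed $(t,x)$, the substitution $s\mapsto s-\tau(x)-t$ preserves null sets. So, with $\tau$ as in (\ref{aper}),
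$$A(s-\tau(x),x)=A(t,x)A(s-\tau(x)-t,T_tx)$$
for almost every $(t,s,x)$. Fix an $s$ for which this holds for almost every $(t,x)$, and put $q(x)=A(s-\tau(x),x)$. For almost every $t$, we have $V_tq=q$ almost everywhere off the set in (\ref{aper}). By continuity in $t$, it follows that $\ell_V(q)\le2\eta$.

(ii) For $\alpha\in[-\pi,\pi)$, let $\theta^\alpha$ be the branch of $\arg h$ with values in $[\alpha-\pi,\alpha+\pi)$. Consider two points $\zeta,\zeta'\in\T$ at angular distance $d\le\pi$. Their arguments in this branch differ by $d$, unless the cut falls between them. That happens for a proportion $d/2\pi$ of the values of $\alpha$. So the mean over $\alpha$ of the absolute difference is at most $2d\le\pi|\zeta-\zeta'|$. Hence, for some $\alpha$,
$$\int\delta k(\delta t)\|T_t\theta^\alpha-\theta^\alpha\|_1\,dt\le\pi\kappa\,\ell_T(h)/\delta .$$
Take $\theta=K^T_\delta\theta^\alpha$.

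(iii) Apply (i) to the cocycle group $V_t=e^{-i\lambda t}T_t$, obtaining $q$. The mean of $\int\rho_n(cq)\,dm$ over constants $c\in\T$ equals $\int_\T\rho_n$. So we may assume that $\int\rho_n(q)\,dm\le\int_\T\rho_n<\e_n$. If $\ell_V(q)$ is small enough, then $z=K^V_{\lambda/2}q$ has the required properties, by (\ref{smooth}) and the Lipschitz property of $\rho_n$. \qed

\noindent{\bf Proof of Theorem \ref{flow}.}\quad Let $L_n$ be a Lipschitz constant for $\sigma_n$ on the closed disc. Starting with $\lambda_1=1$, define $\eta_n$ and choose $\lambda_{n+1}>0$ so that
$$\eta_n=\frac{\e_n\lambda_n}{12\pi\kappa},\qquad \lambda_{n+1}\le\lambda_n,\qquad 2L_{n+1}\lambda_{n+1}\le\eta_n .$$
Let $z_n$ be given by Lemma~\ref{slow}(iii) with $\lambda=\lambda_n$. By the spectral theorem, $\ell_T(z_n)\le3\lambda_n/2$. Hence $\ell_T(\sigma_{n+1}(z_{n+1}))\le\eta_n$.

Choose unimodular $q_n$ with $\ell_V(q_n)\le\eta_n$, and put $h_n=q_n\sigma_n(z_n)$. By (\ref{ell}),
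$$\ell_V(h_{n+1})\le2\eta_n,\qquad \ell_T(q_n\overline{h_{n+1}})\le3\eta_n .$$
Apply Lemma~\ref{slow}(ii) to $q_n\overline{h_{n+1}}$ with $\delta=\lambda_n/4$. This gives $\theta_n$ satisfying (\ref{hyp}). Both $z_n$ and $z_n\theta_n$ have $T$-spectrum in $[\lambda_n/4,\infty)$. Let $f,f_n,g_n,c_n$ be given by Proposition~\ref{product} with $B=H^\infty(T)$.

Fix $\delta>0$ and put $y_n=K^V_\delta h_n$. By (\ref{smooth}), both $\|y_n-h_n\|_1$ and $\|y_n-f_n\|_1$ tend to $0$. Thus $f=\lim g_ny_n$ in $L^2$, and $\spc_Vf\subset[-\delta,\infty)$. Since $\delta$ is arbitrary, $f$ has $V$-spectrum in $[0,\infty)$. So does $f_n=g_n^{-1}f$. By Proposition~\ref{product}(iii),
$$f-c_nf_n=(g_n-c_n)f_n$$
has $V$-spectrum in $[\lambda_n/4,\infty)$. Letting $n\to\infty$, we see that $f\in\M_V$.

Finally, suppose that $\spc_V\xi\subset[\delta,\infty)$. By (\ref{spectra}), $\xi\overline{y_n}\in[H^\infty(T)]$. Therefore
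$$\xi\overline{y_n}f_n\in[f_nH^\infty(T)]=[fH^\infty(T)].$$
These functions converge to $\xi$ in $L^2$. Such $\xi$, for varying $\delta$, are dense in $\M_V$. \qed

\section{Decomposition of Invariant Subspaces}

Fix an invariant subspace $\M$ of $L^2(G)$. For $C\in\Pi$ put
$$\M^C=\Big[\bigcup_{\gamma\in C}\chi_\gamma\M\Big],\qquad \M_C=\bigcap_{\gamma\in C}\chi_\gamma\M,\qquad \W_C=\M^C\ominus\M_C .$$
All three spaces are $L^\infty_C$-modules, and $\M_C\subset\M\subset\M^C$.

\begin{lemma}\label{layers}
For each $C\in\Pi$ there are a $D_C$-measurable set $E_C$ and a function $q_C$, with $|q_C|=1_{E_C}$ and $\W_C=q_CL^2_C$, such that:\\
(i) $(1-1_{E_C})\chi_\gamma\M\subset\M$ for all $\gamma\in C$;\\
(ii) $1_{E_C}\M_C=[q_C\chi_\mu:\mu>C]$ and $\overline{q_C}\,\M\subset L^2_{C\cup P}$;\\
(iii) if $C'\subseteq C$, then $E_{C'}\subset E_C$ and $q_{C'}\overline{q_C}$ is $C$-measurable;\\
(iv) there is a cocycle group $V$ over $T^C$ such that
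$$[\chi_\mu\M:\ \mu>D_C]=q_C\M_V\oplus\M_C .$$
\end{lemma}

\pf If $\mu>C$, then $\chi_\mu\M^C\subset\M_C$. So for $\xi\in\M^C$ and $\xi'\in\W_C$, the product $\xi\overline{\xi'}$ has spectrum in $C\cup P$. If $\xi\in\W_C$ as well, then by symmetry the spectrum lies in $C$. Lemma~\ref{module} now gives $q_C$ and a $C$-measurable set $E_C$.

Since $\W_C$ vanishes off $E_C$, we have $(1-1_{E_C})\M^C\subset\M_C$. This proves (i). If $\xi\in\M_C$, then $\xi$ is orthogonal to $q_CL^2_C$, so the spectrum of $\xi\overline{q_C}$ lies in $\{\mu:\mu>C\}$. Together with the preceding paragraph, this proves (ii). Part (iii) follows from $\W_{C'}\subset\W_C$.

For (iv), let $\N=\overline{q_C}(\M\ominus\M_C)$. For $\gamma\in C$ we have
$$\chi_\gamma\M=q_C\chi_\gamma\N\oplus\M_C.$$
The spaces $\chi_\gamma\N$ decrease as $\gamma$ increases. Their intersection is zero, and their union is dense in $1_{E_C}L^2_C$. Let $Q_r$ be the projection onto $[\chi_\gamma\N:\psi_C(\gamma)>r]$. This family is decreasing and right continuous in $r$. So there is a unitary group $V$ on $1_{E_C}L^2_C$ whose spectral projection for $(r,\infty)$ is $Q_r$.

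From $\chi_\gamma Q_r\overline{\chi_\gamma}=Q_{r+\psi_C(\gamma)}$ we get $V_t\chi_\gamma=e^{it\psi_C(\gamma)}\chi_\gamma V_t$. Hence $V_t(a\xi)=(T^C_ta)(V_t\xi)$ for all $a\in L^\infty_C$. Taking $a=1-1_{E_C}$ shows that $E_C$ is invariant under $T^C$, that is, $D_C$-measurable. Extend $V$ to $L^2_C$ by letting it equal $T^C$ off $E_C$. Then $1_{E_C}\M_V$ is the range of $Q_0$, which gives (iv). \qed

Let $\cD$ be the unital weak-* closed algebra generated by the functions $(1-1_{E_C})\chi_\gamma$, with $C\in\Pi$ and $\gamma\in C$. It is self-adjoint and contains each $1_{E_C}$. Let $B$ be the weak-* closed algebra generated by $\cD$ and $H^\infty$. By Lemma~\ref{layers}(i), $B\M\subset\M$.

A generator of $\cD$ that comes from a subgroup $C'\supseteq C$ vanishes on $E_C$. One that comes from a smaller subgroup is $D_C$-measurable. Therefore
\begin{equation}\label{stop}
1_{E_C}\cD\subset L^\infty_{D_C}.
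\end{equation}
Let $B_0$ be the linear span of the functions $d\,1_{E_C}\chi_\mu$, where $d\in\cD$, $C\in\Pi$, and $\mu$ is a positive element of $C\setminus D_C$. Put $\M_0=[B_0\M]$, which is a $B$-module.

\begin{lemma}\label{wander}
There is a function $q$, with $|q|=1_F\in\cD$, such that $1_F\M=[qB]$ and $(1-1_F)\M=(1-1_F)\M_0$.
\end{lemma}

\pf The space $B_0$ is an algebra and a $\cD$-module. By (\ref{stop}), its elements have integral zero. Every $\chi_\mu$ with $\mu>0$ lies in $\cD+B_0$. Writing $B_0^*$ for the set of complex conjugates, we obtain
\begin{equation}\label{orth}
L^2(G)=[B_0^*]\oplus[\cD]\oplus[B_0].
\end{equation}

The space $\W=\M\ominus\M_0$ is a $\cD$-module. For $\xi,\xi'\in\W$, the product $\xi\overline{\xi'}$ annihilates $B_0$ and $B_0^*$. So does its conditional expectation onto $\cD$. The difference of these two functions also annihilates $\cD$, hence every character, and so it is zero. By Lemma~\ref{module}, $\W=q[\cD]$ with $|q|=1_F\in\cD$. This gives the second identity.

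If $\xi\in\M$, then $\xi\overline q$ annihilates $B_0$, so $\xi\overline q\in[B]$ by (\ref{orth}). This gives the first identity. \qed

Now assume (C). Apply Lemma~\ref{countable} to $\varphi(C)=m(E_C)$. We obtain a countable $\Pi'\subset\Pi$ such that, up to null sets, for every $C\in\Pi$,
\begin{equation}\label{approx}
E_C=\bigcup_{C'\in\Pi',\,C'\subseteq C}E_{C'}=\bigcap_{C'\in\Pi',\,C'\supseteq C}E_{C'} .
\end{equation}

\begin{thm}\label{overB}
Under condition {\rm (C)}, the subspace $\M$ is generated over $B$ by a function of modulus at most $1$.
\end{thm}

\pf Choose representatives of the sets $E_C$, $C\in\Pi'$, that are nested everywhere. Put $\Pi'(x)=\{C\in\Pi':x\in E_C\}$. Partition $G$ into the following sets:
\begin{itemize}
\item $G_\infty$, where $\Pi'(x)$ is empty;
\item $G_C$, for $C\in\Pi'$, where $C$ is the least element of $\Pi'(x)$;
\item $G_*$, where $\Pi'(x)$ is nonempty and has no least element.
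\end{itemize}
This partition is countable, and its indicator functions lie in $\cD$.

For each piece $S$ we will show that either $S\setminus F$ is null, or $1_S\M_0$ has a generator $f_S$ over $B$ with $|f_S|\le1$. In the first case put $f_S=0$. By Lemma~\ref{wander}, the function $q+(1-1_F)\sum_Sf_S$ then generates $\M$ over $B$.

\medskip\noindent{\em Case 1: $S=G_\infty$.} By (\ref{approx}), $1_SB_0=\{0\}$. Take $f_S=0$.

\medskip\noindent{\em Case 2: $S=G_C$.} By (\ref{approx}), $S$ is disjoint from $E_{C'}$, up to a null set, for every $C'\in\Pi$ smaller than $C$. Hence $1_S\chi_\gamma\in\cD$ for $\gamma\in D_C$, and so $1_SH^\infty(T^C)\subset B$. By the definition of $B_0$ and Lemma~\ref{layers}(iv),
\begin{equation}\label{case2}
1_S\M_0=[1_S\chi_\mu\M:\ \mu>D_C]=1_S(q_C\M_V\oplus\M_C).
\end{equation}

Suppose first that $\psi_C(C)$ is dense in $\R$. By Example~\ref{examples}(a) and Theorem~\ref{flow}, $\M_V$ has a generator $g$ over $H^\infty(T^C)$ with $|g|\le1$. Put $f_S=1_Sq_Cg$. Then $[f_SB]$ contains $1_Sq_C\M_V$.

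The spaces $\chi_\gamma\M_V$, $\gamma\in C$, have dense union in $L^2_C$. So $g\ne0$ almost everywhere, and $[gL^\infty_C]=L^2_C$. If $\mu>C$, then $\chi_\mu L_C^\infty\subset H^\infty$, and hence $[f_SB]$ contains $1_Sq_C\chi_\mu$. By Lemma~\ref{layers}(ii), it contains $1_S\M_C$. Thus $[f_SB]=1_S\M_0$.

Suppose next that $\psi_C(C)$ is cyclic, and put $S'=S\setminus F$. For $\mu>D_C$ we have $1_S\chi_{\mu-\lambda_C}\in B$. So (\ref{case2}) gives
$$1_{S'}\M=1_{S'}\M_0\subset\chi_{\lambda_C}1_{S'}\M .$$
By iteration, $1_{S'}\chi_\gamma\M\subset\M$ for every $\gamma\in C$. Therefore $1_{S'}\M^C\subset\M_C$. By (\ref{stop}), $S'$ is $C$-measurable, so $1_{S'}q_C\in\W_C\cap\M_C=\{0\}$. Since $S'\subset E_C$, the set $S'$ is null.

\medskip\noindent{\em Case 3: $S=G_*$.} We may assume that $m(S)>0$. Functions on $S$ will be extended by zero. Enumerate $\Pi'$. For $x\in S$, let $C_1(x)$ be the first member of $\Pi'(x)$ in this enumeration. Let $C_{n+1}(x)$ be the first member of $\Pi'(x)$ that is strictly smaller than $C_n(x)$. This sequence is strictly decreasing. It is coinitial in $\Pi'(x)$, because only finitely many members of the enumeration precede any given one.

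Put $S_{n,C}=\{x\in S:C_n(x)=C\}$. This is a subset of $E_C$ with indicator function in $\cD$, so it is $D_C$-measurable by (\ref{stop}). Define unimodular functions on $S$ by
$$z_n=\sum_{C}1_{S_{n,C}}\chi_{\lambda_C},\qquad q_n=\sum_C1_{S_{n+1,C}}q_C .$$
Let $\cL_n$ be the algebra of bounded functions $a$ on $S$ such that $1_{S_{n,C}}a$ is $C$-measurable for each $C$. It is closed under Borel functional calculus and contains $z_n$. We need five facts.

\smallskip\noindent (a) {\em $\cL_{n+1}\subset\cL_n$ and $z_n\cL_{n+1}\subset B$.} If $a\in\cL_{n+1}$, then $1_{S_{n,C}}a$ is $D_C$-measurable. Its product with $\chi_{\lambda_C}$ is therefore in $H^\infty$.

\smallskip\noindent (b) {\em $q_n\overline{q_{n+1}}\in\cL_{n+1}$.} This follows from Lemma~\ref{layers}(iii).

\smallskip\noindent (c) {\em $z_nq_n\in\M$ and $z_n\overline{q_n}\,\M\subset[B]$.} On $S_{n,C}\cap S_{n+1,C'}$ we have $z_n=\chi_{\lambda_C}$, $q_n=q_{C'}$, and $\lambda_C>C'$. Apply Lemma~\ref{layers}(ii) on each such set, and add.

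\smallskip\noindent (d) {\em $z_n$ is uniformly distributed on $\T$ under the normalized measure on $S$.} Indeed, $1_{S_{n,C}}$ is orthogonal to $\chi_{j\lambda_C}$ for $j\ne0$.

\smallskip\noindent (e) {\em $1_S\M_0=[z_n\M:n\ge1]$.} Each $z_n$ is a bounded pointwise limit of elements of $B_0$, which gives one inclusion. For the other, let $C\in\Pi$, and let $\mu\in C\setminus D_C$ be positive. By (\ref{approx}), the sets $Y_n=\{x\in S:C_n(x)\subsetneq C\}$ increase to $S\cap E_C$, up to a null set. Since $1_{Y_n}\chi_\mu\overline{z_n}\in B$, we have $1_{Y_n}\chi_\mu\M\subset z_n\M$. Now let $n\to\infty$.

\smallskip
Put $h_n=q_n\sigma_n(z_n)$, and let $\theta_n$ be the principal argument of $q_n\overline{h_{n+1}}$. By (b), $\theta_n\in\cL_{n+1}$. By (a), both $z_n$ and $z_n\theta_n$ lie in $B$. By (d), condition (\ref{hyp}) holds. Apply Proposition~\ref{product} on $S$ with the algebra $1_SB$, obtaining $f,f_n,g_n,c_n$.

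For $n>k$, (a) and (c) give
$$z_kh_n=\big(z_k\overline{z_n}\sigma_n(z_n)\big)(z_nq_n)\in\M .$$
Since $f=\lim g_nh_n$, it follows that $z_kf\in\M$ for all $k$. Hence $z_nf_n\in\M$. For $k<n$, (a) shows that $z_k$ and $z_k\theta_k$ lie in $z_n^2B$. So $g_n-c_n\in z_n^2B$, and
$$f-c_nf_n=(g_n-c_n)f_n\in z_n\M .$$
By (e), $f\in1_S\M_0$.

Conversely, let $\xi\in\M$ and $n>k$. By (a) and (c),
$$z_k\xi\overline{h_n}=\big(z_k\overline{z_n}\,\overline{\sigma_n(z_n)}\big)(z_n\overline{q_n}\xi)\in[B].$$
Thus $z_k\xi\overline{h_n}f_n\in[f_nB]=[fB]$. These functions tend to $z_k\xi$ in $L^2$ as $n\to\infty$. By (e), $[fB]=1_S\M_0$, and we take $f_S=f$. \qed

\section{Generalized Beurling Theorems}

We can now state the main result.

\begin{thm}\label{main}
Let $G$ be a compact abelian group with ordered dual, and let $1\le p\le\infty$. The following are equivalent:\\
(i) every invariant subspace of $L^p(G)$ is generated by one bounded function;\\
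(ii) every invariant subspace of $L^p(G)$ is generated by a countable set;\\
(iii) the order satisfies condition {\rm (C)}.\\
In particular, (i) holds if the order is archimedean or if $G$ is metrizable.
\end{thm}

To finish the proof we must pass from $B$ back to $H^\infty$. We keep the notation of Section~5.

\begin{lemma}\label{weight}
Assume {\rm (C)}. There is $w\in\cD$, with $0<w\le1$ almost everywhere, such that $[wfH^\infty]=[fB]$ for every bounded $f$.
\end{lemma}

\pf For $C\in\Pi'$ put $d_C=(1-1_{E_C})\overline{\chi_{\lambda_C}}$. If $\gamma\in C$, then for large $j$ we have
$$(1-1_{E_C})\chi_\gamma=d_C^j\,\chi_{\gamma+j\lambda_C},\qquad \gamma+j\lambda_C>0.$$
By the second identity in (\ref{approx}), $B$ is therefore the weak-* closed algebra generated by $H^\infty$ and the countably many functions $d_C$.

By (\ref{v}) and the Borel--Cantelli Lemma, there are polynomials $s_k$, with $s_k(0)=0$, that tend to $1$ almost everywhere on $\T$. Put
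$$a_{C,k}=d_C\,s_k(\chi_{\lambda_C})^2.$$
These functions belong to $\cD$. They also belong to $H^\infty$, since $E_C$ is $D_C$-measurable. As $k\to\infty$ they tend to $d_C$ almost everywhere, so $M_C=\sup_k|a_{C,k}|$ is finite almost everywhere.

Choose positive constants $b_C$ with $\sum_{C\in\Pi'}m\{M_C>b_C\}<\infty$, and put
$$w=\Big(1+\sup_{C\in\Pi'}M_C/b_C\Big)^{-1}.$$
Then $w\in\cD$, $w>0$ almost everywhere, and each $wM_C$ is bounded. By dominated convergence, $wfa\,a_{C,k}\to wfa\,d_C$ in $L^2$ for each $a\in H^\infty$.

So $[wfH^\infty]$ is invariant under every $d_C$, and hence under $B$. It contains $f=\lim_{\eta\downarrow0}wf/(w+\eta)$, and therefore contains $[fB]$. The reverse inclusion holds because $w\in B$. \qed

\noindent{\bf Proof of Theorem \ref{main}.}\quad Assume (iii). For $p=2$, statement (i) follows from Theorem~\ref{overB} and Lemma~\ref{weight}. The correspondence of Proposition~\ref{lp} preserves inclusions, so it matches the subspaces generated by a given bounded function. This gives (i) for all $p$. Clearly (i) implies (ii).

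Suppose that (iii) fails, and let $(C_\alpha)_{\alpha<\omega_1}$ be strictly monotone. If it is increasing, put $S_\alpha=P\cup C_\alpha$. If it is decreasing, put $S_\alpha=\{\mu:\mu>C_\alpha\}$. In both cases the sets $S_\alpha$ increase strictly and satisfy $S_\alpha+P\subset S_\alpha$. Let $S$ be their union. Every integrable function has countable spectrum, so any countable subset of the invariant subspace $L^p_S$ lies in some $L^p_{S_\alpha}$. That is a smaller invariant subspace, so (ii) fails. \qed

Two reformulations are immediate. The second uses multiplication by a generator $f$, with weight $|f|^2$. In the language of prediction theory, it says that every invariant subspace is the past of a stationary process with bounded spectral density.

\begin{cor}
Assume {\rm (C)}.\\
(i) Every weak-* closed ideal of $H^\infty$ is the weak-* closure of a principal ideal.\\
(ii) Every invariant subspace of $L^2(G)$ is unitarily equivalent, as an $H^\infty$-module, to the closure of $H^\infty$ in $L^2(W\,dm)$ for some bounded weight $W\ge0$.
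\end{cor}

On the circle, de Leeuw and Rudin \cite{dlr} proved that the extreme points of the unit ball of $H^1$ are the outer functions of norm one. An outer function has nonzero mean. Our last result shows that this description fails for dense orders.

\begin{cor}
Assume {\rm (C)}, and suppose that $\Gamma$ has no least positive element. Then the unit ball of $H^1$ has a bounded extreme point of mean zero.
\end{cor}

\pf Let $f$ be a bounded generator of $H^1_0$ with $\|f\|_1=1$. Then $f\ne0$ almost everywhere. Suppose that $f$ is the midpoint of two elements $f',f''$ of the unit ball of $H^1$. Equality in the triangle inequality gives $f'=af$, with $0\le a\le2$.

Since $afH^\infty\subset H^1$, we have $aH^1_0\subset H^1$. Thus $\widehat a(\gamma)=0$ whenever $\gamma+\mu<0$ for some $\mu>0$. As there is no least positive element, this covers every $\gamma<0$. The real function $a$ is therefore constant, and $a=1$ because $\|f'\|_1=1$. \qed

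\end{document}
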